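\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Opt}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The delay of KPP fronts in slowly varying media,\\ for diffusions and for the Langevin equation with strong damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
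\maketitle

\begin{abstract}
We consider a KPP reaction in a slowly varying medium in $\R^d$. The transport is either the Langevin dynamics with state dependent damping of order $\e^{-1}$, or its vanishing mass approximation. Large deviation theory gives the limit $T(q)$, as $\e\downarrow0$, of the time at which the front reaches a point $q$. We prove that this time is
\[T(q)+\A(q)\,\e^{2/3}+o(\e^{2/3}),\]
where $\A(q)$ is given by the first zero of the Airy function and an explicit integral along an optimal path. The result holds in every dimension and at every point, with no regularity assumption on the limiting front and no uniqueness or non-degeneracy assumption on the optimal paths. When $\A(q)=0$, the correction is $O(\e|\log\e|)$.

We also find the second term of the large deviation asymptotics ahead of the front, and show that $\e^{2/3}$ is the optimal rate in the limit theorems of Freidlin and of Evans and Souganidis.
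\end{abstract}

\section{Introduction}

Fix $\e>0$, and let particles in $\R^d$ move according to the Langevin equation
\begin{equation}\label{lang}
\ddot q^{\,\e}=b(q^\e)-\frac{\alpha(q^\e)}{\e}\,\dot q^{\,\e}+\si(q^\e)\dot W,\qquad q^\e(0)=q,\quad \dot q^{\,\e}(0)=p,
\end{equation}
where $W$ is a standard Wiener process. If the particles also take part in a reaction of KPP type, one is led to the problem
\begin{equation}\label{kin}
\left\{\begin{aligned}
&\partial_tu^\e=\tfrac12\tr(\si\si^*D^2_pu^\e)+\Big(b-\frac{\alpha p}\e\Big)\cdot\nabla_pu^\e+p\cdot\nabla_qu^\e+c(q,u^\e)\,u^\e,\\
&u^\e(0,q,p)=g(q).
\end{aligned}\right.
\end{equation}
The front moves on the time scale $\e^{-1}$, so we put $q_\e(t)=q^\e(t/\e)$ and $u_\e(t,\cdot)=u^\e(t/\e,\cdot)$. Then, with a new Wiener process $w$,
\begin{equation}\label{second}
\e^2\ddot q_\e=b(q_\e)-\alpha(q_\e)\dot q_\e+\sqrt\e\,\si(q_\e)\dot w,\qquad q_\e(0)=q,\quad \dot q_\e(0)=p/\e.
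\end{equation}
Write $B=\alpha^{-1}b$, $S=\alpha^{-1}\si$ and $a=SS^*$. Without the inertial term, \eqref{second} becomes
\begin{equation}\label{first}
\dot q_\e=B(q_\e)+\sqrt\e\,S(q_\e)\dot w,\qquad q_\e(0)=q,
\end{equation}
and \eqref{kin} becomes the classical KPP equation in a slowly varying medium,
\begin{equation}\label{par}
\partial_tu_\e=\frac\e2\tr(a\,D^2u_\e)+B\cdot\nabla u_\e+\frac1\e\,c(q,u_\e)\,u_\e .
\end{equation}
In both models $u_\e$ tends to $0$ for $t<T(q)$ and to $1$ for $t>T(q)$. Here $T(q)$ is the least duration of a path from $q$ to the support of $g$ along which the accumulated action never exceeds the accumulated growth rate.

\medskip

The purpose of this paper is to find the next term. We prove that, in both models, the front reaches $q$ at the time
\begin{equation}\label{main}
T(q)+\e^{2/3}\,\varrho_*\,\min_f\int_0^{T(q)}\frac{c(f(s),0)^{1/3}\,\dot E_f(s)^{2/3}}{E_f(s)^{5/3}}\,ds+o(\e^{2/3}).
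\end{equation}
The minimum is over the optimal paths, $E_f$ is the energy of the path $f$, and $-\varrho_*=-2.338\ldots$ is the largest zero of the Airy function. The energy of an optimal path is non-decreasing, and it can increase only where the constraint is active. Thus the delay accumulates on the arcs where the non-linearity holds the front back. If some optimal path has constant energy, the correction is $O(\e|\log\e|)$, so that no intermediate order occurs.

In Section \ref{appl} we deduce the corresponding expansion for first passage times of branching diffusions, discuss the accuracy of the Huygens principle, and compute an example.

\medskip

The limit $T$ was found for \eqref{par} by Freidlin, first under his Condition (N) \cite{fr85} and then in general \cite{fr91}, and by Evans and Souganidis \cite{es} through viscosity solutions. Cerrai and Freidlin \cite{cf} proved that \eqref{second} and \eqref{first} have the same action functional, and used this to carry the description of the front over to \eqref{kin}. Their paper is our starting point. For branching Brownian motion with space dependent rate, the same constrained variational problem appears in \cite{bbhhr}. All these results concern the leading order.

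Corrections are well understood when the medium has a translation symmetry in space. In homogeneous and periodic media the delay is logarithmic, which is the order $\e|\log\e|$ in our variables; see \cite{bramson,gartner,rrr,hnrr,shabani}. For one-dimensional media that vary slowly \emph{in time only}, a delay of order $\e^{2/3}$ was discovered by Fang and Zeitouni \cite{fz}. The Airy constant was then obtained by Nolen, Roquejoffre and Ryzhik \cite{nrr}, Maillard and Zeitouni \cite{mz} and Mallein \cite{mallein}. These are the works closest to ours. The integral in \eqref{main} has the form of the one in \cite{mallein}, with the energy in place of the tilting parameter. From these papers we also take the mechanism behind the delay, namely a Brownian motion pushed against a wall by a linear potential. Polynomial corrections are known for some particular space dependent branching rates as well \cite{rs,bgp}. For general space dependent coefficients, as far as we know, neither the correction nor the sharp rate of convergence had been determined, even for \eqref{par} with $d=1$.

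\medskip

When the medium depends on time only, the variational problem is convex, and one change of measure handles all trajectories. This fails in our case, and it is the main difficulty. There may be many optimal paths, they may be degenerate, and the limiting front may have corners and jumps. We sort the trajectories into polynomially many classes, according to finitely many of their time averages. To each class we attach a penalized variational problem, which has its own Lagrange multiplier, and the penalty supplies the missing convexity. A second difficulty is that the integral in \eqref{main} is concave in the multiplier, so that it could drop in a weak limit. We show that the multipliers converge strongly.

\section{The problem and the method}

We treat \eqref{second} and \eqref{first} together. The state of the particle is $z_\e=(q_\e,p_\e)$, where $p_\e=\e\dot q_\e$ for \eqref{second}. For \eqref{first} the variable $p$ is to be ignored. The following conditions are in force throughout.

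\begin{Hypothesis}\label{H}
\begin{enumerate}
\item The vector field $b$ and the $d\times d$ matrices $\alpha$ and $\si$ belong to $C^2_b(\R^d)$. The matrix $\si$ has a bounded inverse, and $\alpha(q)v\cdot v\ge\alpha_0|v|^2$ for some $\alpha_0>0$.
\item The function $c(q,u)$ is Lipschitz on $\R^d\times[0,1]$, with $c(q,1)=0$ and $0<c(q,u)\le c(q,0)$ for $u<1$. The function $c(q):=c(q,0)$ belongs to $C^2_b(\R^d)$, and
\begin{equation}\label{c0}
c_0:=\inf_q\Big(c(q)-\tfrac12|\si^{-1}b(q)|^2\Big)>0.
\end{equation}
\item The Borel function $g:\R^d\to[0,1]$ has non-empty support $G_0$. There is $k_0\geq1$ such that every ball of radius $r\le1$ centered in $G_0$ contains a ball of radius $r/k_0$ on which $g\ge r^{k_0}/k_0$.
\end{enumerate}
\end{Hypothesis}

For $b=0$, which is the case considered for fronts in \cite{cf}, condition \eqref{c0} only says that $\inf c>0$. The third condition holds, for example, for the indicator function of a half-space or of a bounded Lipschitz domain.

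As in \cite{fr85,cf}, $u_\e$ is the unique solution with values in $[0,1]$ of the Feynman--Kac equation
\begin{equation}\label{fk}
u_\e(t,z)=\E_z\,g(q_\e(t))\exp\Big(\frac1\e\int_0^tc\big(q_\e(s),u_\e(t-s,z_\e(s))\big)\,ds\Big).
\end{equation}

We introduce
\[L(q,v)=\tfrac12|\si^{-1}(\alpha v-b)|^2,\qquad H(q,\la)=c(q)+B(q)\cdot\la+\tfrac12a(q)\la\cdot\la .\]
Then $c-L=\min_\la(H-\la\cdot v)$, and $H\ge c_0$. The \emph{momentum} and the \emph{energy} of a path $f\in H^1(0,\theta;\R^d)$ are
\[\la=a^{-1}(f)\big(\dot f-B(f)\big),\qquad E_f=H(f,\la)=c(f)+\tfrac12|\si^{-1}\alpha\dot f|^2-\tfrac12|\si^{-1}b|^2.\]
Given $y\ge0$, the \emph{reserve} of the path is
\[y_f(s)=y+\int_0^s\big(c(f)-L(f,\dot f)\big)\,dr,\]
and $f$ is \emph{admissible} if $y_f\ge0$ on $[0,\theta]$. Let $T(q,y)$ be the infimum of the durations of the admissible paths from $q$ to $G_0$, and let $T(q)=T(q,0)$. We denote by $\Opt(q,y)$ the set of paths attaining the infimum, and call them optimal. We also need the function
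\begin{equation}\label{Rt}
\tilde R(t,q)=\sup\Big\{\min_{0\le s\le t}\int_0^s\big(c(f)-L(f,\dot f)\big)\,dr\ :\ f(0)=q,\ f(t)\in G_0\Big\}
\end{equation}
of \cite{fr91,cf}. Both extrema are attained, since the action is coercive and weakly lower semicontinuous in $H^1$.

By \eqref{c0}, there is $v_0>0$ such that $c(q)-L(q,v)\ge c_0/2$ for $|v|\le v_0$. A path with constant velocity of modulus at most $v_0$ will be called a \emph{slow segment}. Adding slow segments at the ends of a path shows that $T(q,y)$ is finite and Lipschitz continuous, and that
\begin{equation}\label{RT}
\tilde R(t,q)\ge-y\iff T(q,y)\le t,\qquad\quad T\big(q,-\tilde R(t,q)\big)=t\ \text{ if }0<t\le T(q).
\end{equation}
A linear change of time shows that $\tilde R$ is locally Lipschitz in $t>0$, locally uniformly in $q$.

\begin{Proposition}\label{opt}
Let $q\notin G_0$ and $y\ge0$. For each $f\in\Opt(q,y)$ the momentum and the energy are Lipschitz continuous, and
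\begin{equation}\label{ham}
\dot f=H_\la(f,\la),\qquad \dot\la=-H_q(f,\la)+\om\la,\qquad \om:=\dot E_f/E_f\ge0 .
\end{equation}
Almost everywhere on $\{\om>0\}$ we have $y_f=0$ and $a(f)\la\cdot\la=2c(f)$. The functions $\la$, $\dot\la$ and $\om$ are bounded, locally uniformly in $(q,y)$. Moreover, $\Opt(q,y)$ is compact in $C^1$, and the functional
\begin{equation}\label{A}
\A(f)=\varrho_*\int_0^{T(q,y)}\frac{c(f)^{1/3}\,\om^{2/3}}{E_f}\,ds
\end{equation}
is continuous on it.
\end{Proposition}

We can therefore define
\[\A(q)=\min\{\A(f):f\in\Opt(q,0)\}.\]
We say that \emph{the front reaches $q$ between $t^-_\e$ and $t^+_\e$} if, for every $t_1>T(q)$ and uniformly for bounded $p$,
\[\lim_{\e\to0}\ \sup_{t\le t_\e^-}u_\e(t,q,p)=0,\qquad \lim_{\e\to0}\ \inf_{t_\e^+\le t\le t_1}u_\e(t,q,p)=1 .\]
Our main results are the next two theorems.

\begin{Theorem}\label{T1}
Assume Hypothesis \ref{H}, and let $q\notin G_0$.
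\begin{enumerate}
\item For every $\delta>0$, the front reaches $q$ between
\[T(q)+(\A(q)-\delta)\,\e^{2/3}\quad\text{and}\quad T(q)+(\A(q)+\delta)\,\e^{2/3}.\]
\item If $\A(q)=0$, there is $C$ such that it reaches $q$ between $T(q)-C\e|\log\e|$ and $T(q)+C\e|\log\e|$.
\item For every compact subset of $\R^d\setminus G_0$ there is $C$ such that, uniformly on that set, it reaches $q$ between $T(q)-C\e|\log\e|$ and $T(q)+C\e^{2/3}$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{T2}
Assume Hypothesis \ref{H}. If $q\notin G_0$ and $0<t\le T(q)$, then
\begin{equation}\label{ld2}
\e\log u_\e(t,q,p)=\tilde R(t,q)-\e^{2/3}\min_fE_f(0)\,\A(f)+o(\e^{2/3}),
\end{equation}
where $f$ runs over $\Opt(q,-\tilde R(t,q))$, that is, over the maximizers in \eqref{Rt}. Moreover, on each compact subset of $(0,\infty)\times(\R^d\setminus G_0)\times\R^d$ we have, for small $\e$,
\begin{equation}\label{rate}
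-C\e^{2/3}\le\e\log u_\e-\tilde R\le C\e|\log\e| .
\end{equation}
\end{Theorem}

At this precision, powers of $\e$ in $u_\e$ do not matter. This allows us to replace the given non-linearity by the logistic one, in the spirit of \cite{zlatos}. Consider the system in which particles move independently as $z_\e$, and a particle located at $q$ splits in two at rate $c(q)/\e$. Both children inherit the state of the parent. We write $\bP$ and $\bE$ for the law of this system, started from one particle, and define
\[\Pi_\e(t,z)=\bE_z\Big[1-\prod_i\big(1-g(q^i_\e(t))\big)\Big],\]
the product being over the particles alive at time $t$. By McKean's argument \cite{mckean}, $\Pi_\e$ solves \eqref{fk} with $c(q)(1-u)$ in place of $c(q,u)$.

\begin{Lemma}\label{comp}
There is $C$ such that $\e e^{-Ct}\,\Pi_\e\le u_\e\le\e^{-1}e^{Ct}\,\Pi_\e$ for all $\e\le1$.
\end{Lemma}

\begin{proof}
Call the two functions $u_1,u_2$, in either order, and their growth rates $c_1,c_2$. For some $C$ we have $c(q)-Cu\le c_i(q,u)\le c(q)$. The function $v=\e e^{-Ct}u_1\le\e$ solves the linear equation with potential $\e^{-1}c_1(q,u_1)-C$, which is at most $\e^{-1}c_2(q,v)$. Hence $u_2-v$ is a mild solution of a linear equation with bounded potential, non-negative source and non-negative initial value. By the Feynman--Kac formula, $u_2\ge v$.
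\end{proof}

We shall bound $\Pi_\e$ from above by first moments and from below by weighted second moments. Both bounds rest on the description of optimal paths, to which we turn first.

\section{Proof of Proposition \ref{opt}}

In this section a path of duration $\theta$ is parametrized by $s\in[0,1]$, a prime denotes $d/ds$, and $\|\cdot\|$ is the norm of $L^2(0,1)$. The momentum $\la$, the energy $E$ and the reserve $y(s)$ satisfy
\begin{equation}\label{kinem}
f'=\theta H_\la(f,\la),\qquad y'=\theta E-\la\cdot f'=\theta\big(c(f)-\tfrac12a(f)\la\cdot\la\big).
\end{equation}
For an admissible path with $y(0)=y_0$, the inequality $y(1)\ge0$ gives
\begin{equation}\label{H1b}
|f(1)-f(0)|^2\le\|f'\|^2\le C\theta(y_0+\theta).
\end{equation}

We shall need the following penalized problem. Let $q\notin G_0$, $x\in G_0$, $y_0>0$ and $\Lambda>0$. Let $P$ be an orthogonal projection in $L^2(0,1;\R^d)$, and let $\zeta$ belong to its range. The problem is to
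\begin{equation}\label{pen}
\text{minimize }\ \theta+\Lambda\|Pf-\zeta\|^2\ \text{ subject to }\ f(0)=q,\ f(1)=x,\ y(0)=y_0,\ y\ge0 .
\end{equation}
A minimizer exists, by \eqref{H1b} and lower semicontinuity. We put $\gamma=2\Lambda(Pf-\zeta)$. The next lemma is an instance of the Lipschitz regularity of multipliers for first order state constraints (compare \cite{hager}). We prove it because we need uniform bounds.

\begin{Lemma}\label{kkt}
For each $K$ there are $C,\gamma_0>0$ with the following property. Suppose that a minimizer of \eqref{pen} satisfies $\theta,\theta^{-1},y_0\le K$ and $\|\gamma\|_\infty\le\gamma_0$. Then $\la$ is Lipschitz, and there is a Lipschitz function $\mu>0$ such that, with $\om=-\mu'/\mu$,
\begin{gather}
(\mu\la)'+\theta\mu H_q(f,\la)=\gamma,\qquad\int_0^1\mu E\,ds=1,\qquad \om\ge0,\qquad\om y=0,\qquad y(1)=0,\label{EL}\\
\mu+\mu^{-1}+|\la|+|\la'|+\om\le C.\label{bds}
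\end{gather}
\end{Lemma}

\begin{proof}
For $(\delta\theta,\delta f)\in\R\times C_c^\infty((0,1);\R^d)$, the first variations of the cost and of the reserve are
\[\delta\mathcal J=\delta\theta+\int_0^1\gamma\cdot\delta f\,ds,\qquad \delta y(s)=\int_0^s\big(E\,\delta\theta+\theta H_q\cdot\delta f-\la\cdot\delta f'\big)\,dr .\]
No variation has both $\delta\mathcal J<0$ and $y+\delta y>0$ on $[0,1]$, for a small multiple of it would give a better admissible path. We separate the affine set of the pairs $(-\delta\mathcal J,y+\delta y)$ from the open positive cone of $\R\times C[0,1]$. This gives a number $\nu_0\ge0$ and a measure $\nu\ge0$, not both zero, such that
\[\int y\,d\nu=0,\qquad \nu_0\,\delta\mathcal J=\int\delta y\,d\nu .\]
Put $\mu(s)=\nu((s,1])$. Then $\nu_0=\int\mu E\,ds$, and $\pi:=\mu\la$ has an absolutely continuous version with $\pi'+\theta\mu H_q=\nu_0\gamma$. Since $y_0>0$, the measure $\nu$ has no atom at $0$. As $E\ge c_0$, the equality $\nu_0=0$ would then force $\nu=0$. So we may take $\nu_0=1$.

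Let $[0,s_*)$ be the interval where $\mu>0$. There $\la=\pi/\mu$ is locally bounded and has one-sided limits, and $f$ and $\pi$ are locally Lipschitz. At a zero $s\in(0,s_*)$ of $y$ we have $y'(s-)\le0\le y'(s+)$. By \eqref{kinem}, the first inequality implies $\pi(s)\neq0$. A downward jump of $\mu$ at $s$ would therefore give $y'(s+)<y'(s-)$, which is impossible. Hence $\mu$ is continuous on $[0,s_*)$, and at the zeros of $y$
\begin{equation}\label{contact}
y'=0,\qquad a(f)\la\cdot\la=2c(f),\qquad\la\cdot H_\la=E .
\end{equation}
In particular, at these points $\mu$ equals the locally Lipschitz function $(a(f)\pi\cdot\pi/2c(f))^{1/2}$. Between them $\mu$ is constant. So $\mu$ and $\la$ are locally Lipschitz on $[0,s_*)$.

We now have $\la'=-\theta H_q+\om\la+\gamma/\mu$. Together with the third equality in \eqref{contact}, this gives
\begin{equation}\label{muE}
(\mu E)'=\gamma\cdot f'/\theta .
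\end{equation}
We may also differentiate the second equality in \eqref{contact} almost everywhere on $\{y=0\}$. The coefficient of $\om$ in the result is $4c(f)>0$, so that
\begin{equation}\label{Omega}
\om=\Omega(\theta,f,\la,\gamma/\mu)\,\one_{\{y=0\}}\quad\text{a.e.},
\end{equation}
where $\Omega$ is a continuous function determined by the coefficients.

If $\gamma_0$ is small, \eqref{muE} and \eqref{H1b} show that the oscillation of $\mu E$ on $[0,s_*)$ is at most $1/2$. Since $\int\mu E\,ds=1$, we get $\mu E\ge1/2$ there. Suppose that $y$ vanishes somewhere in $(0,s_*)$. Then every value of $\mu$ on $[0,s_*)$ is taken at a zero of $y$, where $E\le C$ by \eqref{contact}. If $y$ does not vanish, $\mu$ is constant on $[0,s_*)$ and at least $1/\int_0^1E\,ds$. In both cases $\mu\ge1/C$ on $[0,s_*)$.

It follows that $\nu$ has an atom at $s_*$. So $y(s_*)=0$, $y'(s_*-)\le0$ and $\pi(s_*)\ne0$. Since $\pi$ is continuous and vanishes after $s_*$, we must have $s_*=1$. We redefine $\mu(1)=\mu(1-)$. Now $1/2\le\mu E\le3/2$ on $[0,1]$, which bounds $\mu$, $E$ and $\la$. Finally, \eqref{Omega} bounds $\om$, and hence $\la'$.
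\end{proof}

Note that \eqref{contact}, \eqref{muE} and \eqref{Omega} hold for every admissible Lipschitz solution of \eqref{kinem} and \eqref{EL}, also when $y(0)=0$.

\begin{Lemma}\label{cpt}
Let $(\theta_j,f_j)$ be admissible paths that end in $G_0$ and satisfy \eqref{EL} and \eqref{bds}, with a common constant $C$. Suppose that $\|\gamma_j\|_\infty\to0$ and
\[(f_j(0),y_j(0),\theta_j)\to(q,y_0,T(q,y_0)),\qquad q\notin G_0.\]
Then, along a subsequence, $(f_j,\la_j,\mu_j)\to(f,\la,\mu)$ uniformly and $\om_j\to\om$ in $L^1(0,1)$. The limit is an optimal path, it satisfies \eqref{bds} and \eqref{EL} with $\gamma=0$, and $\mu=1/E$.
\end{Lemma}

\begin{proof}
By \eqref{bds}, a subsequence converges uniformly, and $\om_j\to\om$ weakly. The relations \eqref{kinem}, \eqref{EL} and \eqref{bds} pass to the limit, with $\gamma=0$. The limit is admissible and has duration $T(q,y_0)$, and \eqref{muE} gives $\mu E=1$.

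At a point where $y>0$ we have $y_j>0$ for large $j$, so $\om_j\to0$ almost everywhere on $\{y>0\}$. Almost everywhere on $\{y=0\}$, \eqref{Omega} gives
\[\om_j\le\Omega(\theta_j,f_j,\la_j,\gamma_j/\mu_j)_+\longrightarrow\Omega(\theta,f,\la,0)_+=\om .\]
Therefore $(\om_j-\om)_+\to0$ in $L^1$. Since $\int(\om_j-\om)\,ds\to0$, the convergence is strong.
\end{proof}

\begin{proof}[Proof of Proposition \ref{opt}]
Let $f\in\Opt(q,y)$ be parametrized by $[0,1]$. Let $(\theta_j,f_j)$ solve \eqref{pen} with $P$ the identity, $\zeta=f$, $\Lambda=1$, $x=f(1)$ and $y_0=y+1/j$. Then
\[T(q,y+1/j)+\|f_j-f\|^2\le\theta_j+\|f_j-f\|^2\le T(q,y).\]
So $\theta_j\to T(q,y)$, and $f_j\to f$ in $L^2$. By \eqref{H1b} the convergence is uniform. Lemmas \ref{kkt} and \ref{cpt} show that $f$ satisfies \eqref{EL} and \eqref{bds}, with $\gamma=0$ and $\mu=1/E$. In the original time this is \eqref{ham}, with the stated bounds, and the assertion about $\{\om>0\}$ is \eqref{contact}. Lemma \ref{cpt}, applied now to a sequence of optimal paths, gives the compactness of $\Opt(q,y)$ and the continuity of $\A$.
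\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

All times below are less than a fixed $t_1$, all initial reserves are less than $M-1$ for a fixed $M$, and $\e$ is small. We write
\[\mathcal N_K(q)=\{(q',p'):|q'-q|\le K\e,\ |p'|\le K\}.\]
Each line of descent in the branching system carries its own driving Wiener process. Every functional of $w$ can therefore be evaluated along it.

\subsection{Preliminary estimates}

The first lemma is the only place where the two models differ.

\begin{Lemma}\label{red}
For every $K$ there is $K_1$ with the following property. Let $q\in\R^d$, let the initial state belong to $\mathcal N_K(q)$, and put
\[X(t)=q+\int_0^tB(q_\e)\,dr+\sqrt\e\int_0^tS(q_\e)\,dw .\]
Then, with $\bP$-probability at least $1-e^{-M/\e}$, every line of descent satisfies
\begin{equation}\label{reg}
|p_\e(t)|<K_1,\qquad|q_\e(t)-X(t)|<K_1\e,\qquad t\le t_1.
\end{equation}
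\end{Lemma}

\begin{proof}
For \eqref{first} there is nothing to prove. For \eqref{second}, the branching rate is at most $C/\e$. So it is enough to show that a single particle violates \eqref{reg} with probability at most $e^{-M'/\e}$, where $M'$ is arbitrary and $K_1$ depends on $M'$.

We have $dq_\e=dX-\e\,\alpha^{-1}(q_\e)\,dp_\e$ and $\dot q_\e=p_\e/\e$. Integration by parts gives
\[|q_\e(t)-X(t)|\le K\e+C\e\sup_{r\le t}|p_\e(r)|+C\int_0^t|p_\e|^2\,dr .\]
By It\^o's formula, $|p_\e|^2$ has drift at most $C\e^{-1}-\alpha_0\e^{-2}|p_\e|^2$ and quadratic variation at most $C\e^{-1}|p_\e|^2\,dt$. Hence, for a small fixed $\eta>0$, the process $\Phi=\exp(\eta|p_\e|^2/\e)$ has drift at most $k_t\Phi$, where
\[k_t=\frac\eta{\e^2}\Big(C-\frac{\alpha_0|p_\e(t)|^2}{2\e}\Big).\]
Since $\Phi$ is bounded where $k_t>0$, we have $k_t\Phi\le C\e^{-2}$. Also, $\Phi\exp(-\int_0^tk_r\,dr)$ is a supermartingale. These two facts give, respectively,
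\begin{align*}
\Pro\Big(\sup_{t\le t_1}|p_\e|\ge K'\Big)&\le\big(e^{\eta K^2/\e}+Ct_1\e^{-2}\big)e^{-\eta K'^2/\e},\\
\Pro\Big(\int_0^{t_1}|p_\e|^2dt\ge K'\e\Big)&\le\exp\Big(\frac{\eta K^2}\e-\frac{\eta}{\e^2}\Big(\frac{\alpha_0K'}2-Ct_1\Big)\Big).
\end{align*}
It remains to take $K'$ large.
\end{proof}

Since $M$ is arbitrary, Lemma \ref{red} and \cite[Lemma 5.6.18]{dz} show that the solutions of \eqref{second} and \eqref{first} are exponentially equivalent. With \cite[Theorem 5.6.12]{dz}, this gives the large deviation principle of \cite{cf} in the form we need. Namely, $q_\e$ satisfies it in $C([0,t_1];\R^d)$, with speed $\e^{-1}$ and good rate function $\int L(f,\dot f)\,dt$, whenever the initial positions converge and $p_\e(0)$ stays bounded.

It is convenient to modify the system on the exceptional event. Along each line of descent, let $\hat q=q_\e$ until \eqref{reg} first fails, and $\hat q=X$ afterwards, where from now on
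\[dX=B(\hat q)\,dt+\sqrt\e\,S(\hat q)\,dw,\qquad X(0)=q .\]
Let the particles split at rate $c(\hat q)/\e$. Then $|\hat q-X|\le K_1\e$ at all times. The two systems coincide outside an event of probability $e^{-M/\e}$, which is negligible in all our estimates. The moment computations are made in the modified system.

\medskip

Next we define a change of measure. It depends on two deterministic objects. The first is a reference path $f(s)$, $s\in[0,s_1]$, with $f(0)=q$, Lipschitz momentum $\la$, energy $E$ and reserve $y(s)$, $y(0)=y_0$. They are related by \eqref{kinem}, where $\theta=1$ if $s$ is the original time. The second is an increasing bi-Lipschitz clock $\vartheta(s)$ with $\vartheta(0)=0$. We write $X_s=X(\vartheta(s))$, and similarly $\hat q_s$ and $\F_s$, and we define
\[\xi_s=X_s-f(s),\qquad Y_s=y_0+\int_0^sH(\hat q,\la)\,d\vartheta-\int_0^s\la\cdot dX .\]
Let $\Q$ be the measure whose density is the stochastic exponential of $\e^{-1/2}\int S(\hat q)^*\la\cdot dw$. Then
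\begin{equation}\label{gir}
\exp\Big(\frac1\e\int_0^sc(\hat q)\,d\vartheta\Big)\,d\Pro=e^{(Y_s-y_0)/\e}\,d\Q\qquad\text{on }\F_s .
\end{equation}
Under $\Q$ we have $dX=H_\la(\hat q,\la)\,d\vartheta+d\mathcal M$, where $\mathcal M$ is a martingale with $d\langle\mathcal M\rangle=\e\,a(\hat q)\,d\vartheta$. Comparing with \eqref{kinem}, we get
\begin{equation}\label{drift}
\begin{gathered}
d\xi=D\,ds+d\mathcal M,\qquad d(Y-y)=\tilde D\,ds-\la\cdot d\mathcal M,\\
|D|+|\tilde D|\le C_1\big(|\xi|+|\vartheta'-\theta|\big)+C\e .
\end{gathered}
\end{equation}
Moreover, by Taylor's formula,
\begin{equation}\label{taylor}
\begin{gathered}
d(Y-y)=\big[(\vartheta'-\theta)E+\theta H_q(f,\la)\cdot\xi+\mathcal R\big]\,ds-\la\cdot d\xi,\\
|\mathcal R|\le C_1\big(|\xi|^2+|\vartheta'-\theta|^2\big)+C\e .
\end{gathered}
\end{equation}
The constant $C_1$ depends only on the coefficients and on bounds for $\la$, $\theta$ and $\vartheta'$.

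The second part of the next lemma is the weighted second moment method, as in \cite{lyons}.

\begin{Lemma}\label{mom}
\begin{enumerate}
\item If $\varsigma\le s_1$ is a stopping time and $F\in\F_\varsigma$, then
\[\bP(\text{$F$ occurs on some line of descent})\le e^{-y_0/\e}\,\E^\Q\big[e^{Y_\varsigma/\e};F\big].\]
\item Let $N$ be a bounded non-negative $\Q$-martingale with $N_0=1$. Suppose that $N_s\le e^{(Y_s+\kappa)/\e}$ for all $s$, where $\kappa$ is a constant. Then
\[\bP(N_{s_1}>0\text{ on some line of descent})\ge C^{-1}\e\,e^{-(y_0+\kappa)/\e}.\]
\end{enumerate}
\end{Lemma}

\begin{proof}
We use the many-to-one and many-to-two formulas (see \cite{hr}). By \eqref{gir}, the right hand side in the first part is the expected number of particles on which $F$ occurs, when each line is stopped at $\varsigma$.

For the second part, put $Z_s=N_se^{-(Y_s-y_0)/\e}$, so that $Z_s\le e^{(y_0+\kappa)/\e}$. Let $\Sigma$ be the sum of $Z_{s_1}$ over the particles alive at time $\vartheta(s_1)$. The descendants of a particle alive at time $\vartheta(s)$ contribute to $\Sigma$ with conditional mean $Z_s$. Therefore $\bE\Sigma=1$ and, sorting pairs of particles by their splitting time,
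\[\bE\Sigma^2=\E^\Q[N_{s_1}Z_{s_1}]+\frac2\e\int_0^{s_1}\E^\Q[c(\hat q_s)N_sZ_s]\,d\vartheta\le\frac C\e\,e^{(y_0+\kappa)/\e}.\]
Finally, $\bP(\Sigma>0)\ge1/\bE\Sigma^2$.
\end{proof}

We also use a standard support estimate.

\begin{Lemma}\label{tube}
Let $\Xi$ be an It\^o process on $[0,1]$ with $\Xi_0=0$. Suppose that, as long as $|\Xi|<\eta$, its drift is bounded by $K$ and its diffusion matrix lies between $K^{-1}I$ and $KI$. Then, conditionally on the past at time $0$, the event $\sup|\Xi|<\eta$ has probability at least $1/C$, where $C=C(K,\eta,d)$.
\end{Lemma}

\begin{proof}
Put $\phi=\eta^2-|\Xi|^2$. While $\phi>0$, the drift of $\phi^2$ is at least
\[4|\Xi|^2/K-C\phi=4\eta^2/K-C'\phi\ge-C''\phi^2.\]
So $e^{C''s}\phi^2$, stopped at its first zero, is a submartingale. The probability in question is thus at least $e^{-C''}$.
\end{proof}

By subtracting a Lipschitz curve, we get the same bound for a tube around that curve.

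\begin{Lemma}\label{poly}
Let $f$ be a path starting at $q$, with duration $s_1\geq\e$ and initial reserve $0$. Suppose that either
\begin{enumerate}
\item[(a)] $f$ is a slow segment, or
\item[(b)] $f\in\Opt(q,0)$ and $\A(f)=0$.
\end{enumerate}
For every $K$ there is $C$ such that, from any initial state in $\mathcal N_K(q)$, some particle is in $\mathcal N_C(f(s_1))$ at time $s_1$ with probability at least $\e^C$. In case (a), $C$ does not depend on the segment.
\end{Lemma}

\begin{proof}
Take $\theta=1$ and $\vartheta(s)=s$. Choose $\eta>0$ such that $|\la|\le2\eta$ implies $\dot y\ge c_0/2$. Define
\[r(s)=\sqrt{\e\,\big(\e+\min(s,s_1-s)\big)},\qquad \psi(s)=-(r(s)-\e)\,\la(s),\]
and let $F$ be the event that $|\xi-\psi|<\eta r$ on $[0,s_1]$.

Cut $[0,s_1]$ into $O(|\log\e|)$ intervals $I$, on each of which $r^2$ is comparable to $\e|I|$. Suppose that $|\xi-\psi|\le\eta r/2$ at the left end of $I$. We rescale time by $|I|$ and space by $\sqrt{\e|I|}$, and use \eqref{drift} and Lemma \ref{tube}. With conditional $\Q$-probability at least $1/C$, the ratio $(\xi-\psi)/r$ stays within $\eta/2$ of the affine function joining its initial value to $0$. By induction, $\Q(F)\ge\e^C$.

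As long as $|\xi-\psi|<\eta r$, \eqref{taylor} gives
\[Y_s=y(s)-\la(s)\cdot\xi_s+\int_0^s(H_q+\dot\la)\cdot\xi\,ds'+O(\e).\]
We claim that $Y_s\ge-C\e$. In case (a), $y(s)\ge c_0s/2$, while the other terms are $O(\sqrt{\e(\e+s)})$, and the claim follows. In case (b) the integral vanishes, by \eqref{ham}. If $|\la(s)|\ge\eta$, then
\[-\la\cdot\xi\ge(r-\e)|\la|^2-\eta r|\la|\ge-C\e .\]
If $|\la(s)|<\eta$, then $\dot y\ge c_0/2$ on $[(s-1/C)_+,s]$, because $\la$ is Lipschitz. So $y(s)\ge s/C$, and we conclude as in case (a).

We can now apply the second part of Lemma \ref{mom}, with $N_s=\Q(F|\F_s)/\Q(F)$ and $\kappa=C\e|\log\e|$. On $F$ we have $|\xi_{s_1}|<\eta\e$, and Lemma \ref{red} completes the proof.
\end{proof}

We record two consequences. Using a slow segment that ends at the center of one of the balls of Hypothesis \ref{H}, of radius $C\e$, we get for bounded $p$
\begin{equation}\label{enter}
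\Pi_\e(t,q,p)\ge\e^C\qquad\text{if }\ \dist(q,G_0)/v_0+C\e\le t\le t_1.
\end{equation}
Let $\mathsf T_\e$ be the first time at which some particle is in $G_0$. By \eqref{enter} and the strong Markov property at $\mathsf T_\e$,
\begin{equation}\label{hit}
\sup_{t'\le t}\Pi_\e(t',q,p)\le\bP(\mathsf T_\e\le t)\le\e^{-C}\,\Pi_\e(t+C\e,q,p)+e^{-M/\e}.
\end{equation}

\subsection{The upper bound}

\begin{Proposition}\label{up}
\begin{enumerate}
\item For every $k$ and every compact set of points $(q,y,p)$ with $q\notin G_0$, there is $A$ such that, on this set and for small $\e$,
\[\Pi_\e\big(T(q,y)-A\e|\log\e|,q,p\big)\le\e^ke^{-y/\e}.\]
\item Let $q\notin G_0$, $y\ge0$ and $\tau\in\R$, and suppose that
\[J:=\min_{f\in\Opt(q,y)}E_f(0)\big(\A(f)-\tau\big)>0 .\]
Then, uniformly for bounded $p$,
\[\e\log\Pi_\e\big(T(q,y)+\tau\e^{2/3},q,p\big)\le-y-(J-o(1))\,\e^{2/3}.\]
\end{enumerate}
\end{Proposition}

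\begin{proof}
We work along a sequence $\e\to0$, on which $p$ may depend, and in the first part also $(q,y)$. It is enough to prove the bounds along a subsequence, with $o(1)$ replaced by any given positive number. So we assume that $(q,y)\to(\bar q,\bar y)$. Let $t$ be the time in the statement; it tends to $\bar T=T(\bar q,\bar y)$.

The proof uses a large integer $n$, independent of $\e$. The numbered constants $C_i$ depend only on the compact set and on $\tau$, and not on $n$, $A$ or the sequence. The constant $C$ may depend on anything except $\e$. All paths are parametrized by $[0,1]$, and the clock is $\vartheta(s)=ts$. We shall bound the probability that some particle is in $G_0$ at time $t$.

\smallskip
\emph{Step 1: localization.} Fix $\rho>0$. Let $\mathcal C$ be the closed set of the paths that end in $G_0$ and have uniform distance at least $\rho$ from $\Opt(\bar q,\bar y)$. Take $f\in\mathcal C$ with $f(0)=\bar q$ and finite action. With duration $\bar T$ and initial reserve $\bar y$, it is not admissible, so $y_f(s)<0$ for some $s$. By the large deviation upper bound and lower semicontinuity, the expected number of particles alive at time $ts$ that have stayed close enough to $f$ is at most $\exp((y_f(s)/2-\bar y)/\e)$.

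Finitely many such neighborhoods cover the part of $\mathcal C$ where the action is at most $M+t_1\sup c$. The expected number of particles whose paths lie in the rest of $\mathcal C$ is at most $e^{-(M-o(1))/\e}$. Hence, for some $\eta>0$, the probability that a line of descent lies in $\mathcal C$ is at most $e^{-(\bar y+\eta)/\e}$.

We now let $\rho=\rho_\e\to0$ slowly enough. Outside an event of probability $e^{-(y+\sqrt\e)/\e}$, every particle that is in $G_0$ at time $t$ has a path within $\rho_\e$ of $\Opt(\bar q,\bar y)$.

Let $P$ be the orthogonal projection on the functions that are constant on each interval $[i/n,(i+1)/n)$. The possible values of $(PX,q_\e(t))$ for these particles form a bounded subset of $\R^{nd}\times G_0$. Choose in it an $\e$-net with at most $C\e^{-(n+1)d}$ points. For a point $(\zeta,x)$ of the net, consider the event that some line of descent satisfies
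\begin{equation}\label{cell}
\|PX-\zeta\|\le\e,\qquad|X_1-x|\le(K_1+1)\e .
\end{equation}
Fix the point $(\zeta,x)$ for which this event is most likely, and call its probability $\pi_\e$. Then
\begin{equation}\label{union}
\Pi_\e(t,q,p)\le C\e^{-(n+1)d}\,\pi_\e+2e^{-(y+\sqrt\e)/\e}.
\end{equation}

\emph{Step 2: the reference path.} Let $(\theta,f)$ solve \eqref{pen} with these $P$, $\zeta$ and $x$, with $\Lambda=n^2$, and with $y_0=y+\e$. Then
\begin{equation}\label{theta}
\theta\ge T(q,y_0)\ge T(q,y)-C\e .
\end{equation}
Along a subsequence, $(\zeta,x)\to(Pf^0,f^0(1))$ for some $f^0\in\Opt(\bar q,\bar y)$. Adding short slow segments at both ends of $f^0$, we see that the minimum in \eqref{pen} is at most $\bar T+o(1)$. With \eqref{theta}, this gives $\theta\to\bar T$ and $\|Pf-\zeta\|\to0$. Since $P$ has finite rank, $\|\gamma\|_\infty\to0$. So Lemmas \ref{kkt} and \ref{cpt} apply. Passing to a subsequence, $(f,\la,\mu)\to(\bar f,\bar\la,\bar\mu)$ uniformly and $\om\to\bar\om$ in $L^1$, where $\bar f\in\Opt(\bar q,\bar y)$.

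We take $f$ as the reference path. For the rest of the proof, $y(s)$ denotes its reserve. Define
\begin{equation}\label{V}
V_s=\mu(0)y_0+\int_0^s\mu\,dY=\mu(s)Y_s+\int_0^s\om\mu Y\,dr .
\end{equation}
Since $\om(s)y(s)=0$, we also have $V_s=\mu(s)y(s)+\int_0^s\mu\,d(Y-y)$. We insert \eqref{taylor}, integrate by parts and use \eqref{EL}, to get
\[V_1=t-\theta+\int_0^1\gamma\cdot\xi\,ds-\mu(1)\la(1)\cdot\xi_1+\int_0^1\mu\mathcal R\,ds .\]
Under \eqref{cell} we have $\gamma=-2n^2P\xi+O(\e)$ and $\xi_1=O(\e)$. Therefore
\begin{equation}\label{V1}
V_1\le t-\theta-2n^2\|P\xi\|^2+C_2\big(\|\xi\|^2+|t-\theta|^2\big)+C\e .
\end{equation}

\emph{Step 3: the quadratic term.} The penalty controls $P\xi$. The rest of $\xi$ is controlled by the noise. Put
\[Q_s=\int_0^s\big|\mathcal M_r-\mathcal M_{\lfloor nr\rfloor/n}\big|^2\,dr .\]
Conditionally on $\F_{\lfloor nr\rfloor/n}$, the increment in this formula is sub-Gaussian, with variance of order $\e/n$. By Jensen's inequality on each of the $n$ intervals, there is $C_3$ such that
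\[\E^\Q\exp\Big(\frac{n^2Q_1}{C_3\e}\Big)\le2^n .\]
Also, $\|\xi-P\xi\|^2\le2Q_1+2n^{-2}\|D\|^2$. For $n$ large and $\e$ small, \eqref{drift} then gives
\begin{equation}\label{xi}
\|\xi\|^2\le2\|P\xi\|^2+4Q_1+|t-\theta|^2+\e .
\end{equation}

Let $\kappa>0$, and let $\varsigma_1$ be the first time at which $Y_s\le n^2Q_s/C_3-\kappa$. By the first part of Lemma \ref{mom},
\begin{equation}\label{s1}
\bP(\varsigma_1\le1\text{ on some line of descent})\le2^ne^{-(y_0+\kappa)/\e}.
\end{equation}
Call a line of descent \emph{good} if it satisfies \eqref{cell} and $\varsigma_1>1$. On a good line, \eqref{V} gives
\[V_1\ge\mu(1)\,n^2Q_1/C_3-\mu(0)\kappa .\]
We combine this with \eqref{V1} and \eqref{xi}. If $n$ is large, the term $C_2\|\xi\|^2$ is absorbed, and
\[n^2\|\xi\|^2/C_4\le t-\theta+C_4\kappa+C\big(|t-\theta|^2+\e\big).\]
Since $t-\theta\to0$, every good line satisfies
\begin{equation}\label{key}
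\frac{n^2}{C_4}\|\xi\|^2+\frac12|t-\theta|\le2(t-\theta)_++C_4\kappa+C\e .
\end{equation}

This proves the first part. Indeed, there $\theta-t\ge A\e|\log\e|-C\e$, by \eqref{theta}. If $\kappa=A\e|\log\e|/(4C_4)$, then \eqref{key} is impossible and there are no good lines. So \eqref{s1} bounds $\pi_\e$, and in \eqref{union} it is enough to fix $n$ and then take $A$ large.

\smallskip
\emph{Step 4: the Airy bound.} For the second part we take $\kappa=J\e^{2/3}$. By \eqref{theta}, $t-\theta\le\tau\e^{2/3}+C\e$. In view of \eqref{key}, we may assume that $|t-\theta|\le C\e^{2/3}$, for otherwise there are no good lines. Fix a small $\delta>0$. If $n$ is large, \eqref{key} and \eqref{V1} show that on good lines
\begin{equation}\label{good}
\|\xi\|\le C_5\,\e^{1/3}/n,\qquad V_1\le(\tau+\delta)\,\e^{2/3}.
\end{equation}

Put $\varrho=(1-\delta)\varrho_*$. There is a positive function $\varphi\in C^2(\R)$, with $\varphi'$ of compact support, such that
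\[\varphi''(\chi)\le(\chi-\varrho)\varphi(\chi),\qquad\chi\ge0 .\]
To construct it, take $\varrho<\varrho'<\varrho_*$. The function $\mathrm{Ai}(\chi-\varrho')$ is positive on $[0,\infty)$ and satisfies the inequality strictly. The inequality survives the addition of a small positive constant. We then cut off the Airy term far enough to the right, and extend the result to $\chi<0$. Let $\chi_*=\varrho+\sup|\varphi''|/\varphi$. Note that $\varphi$ depends only on $\delta$.

For a smooth function $\beta>0$ on $[0,1]$, put
\[\Gamma=\tfrac12\,\theta\,\mu^2\beta^2\,a(f)\la\cdot\la .\]
We claim that $\beta$ can be chosen independently of $\e$, with $\beta\le C_6$, so that for small $\e$
\begin{equation}\label{beta}
\varrho\int_0^1\mu\Gamma\,ds\ge(1-\delta)\A(\bar f)-\delta,\qquad\chi_*\int_0^1\Big(\Gamma-\frac{\om}{\mu\beta}\Big)_+ds\le\delta .
\end{equation}
As $\om\to\bar\om$ in $L^1$, it is enough to obtain strict inequalities for the limiting path. Let $\beta$ tend, boundedly and almost everywhere, to $\bar\mu^{-1}(\bar\om/\bar Tc(\bar f))^{1/3}$. By \eqref{contact}, both $\Gamma$ and $\bar\om/(\bar\mu\beta)$ then tend to $(\bar Tc(\bar f))^{1/3}\bar\om^{2/3}$ almost everywhere. In the present parametrization,
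\[\A(\bar f)=\varrho_*\int_0^1\bar\mu\,\big(\bar Tc(\bar f)\big)^{1/3}\,\bar\om^{2/3}\,ds,\]
and the claim follows by dominated convergence.

Let $m=(1-\delta)\A(\bar f)-\tau-3\delta$. Since $1/\bar\mu(0)=E_{\bar f}(0)$, we have $m/\mu(0)\ge J-C_7\delta>0$. Define
\[U_s=V_s-\mu(s)y(s)+\e^{2/3}\Big(m-\varrho\int_0^s\mu\Gamma\,dr\Big),\qquad\chi_s=\e^{-2/3}\beta(s)U_s .\]
The process $U+\mu y$ is positive at $s=0$. Let $\varsigma_2$ be its first zero. By \eqref{good} and \eqref{beta}, the event
\[F=\Big\{\varsigma_2\le1,\ \int_0^{\varsigma_2}|\xi|\,ds\le C_5\,\e^{1/3}/n\Big\}\]
occurs on every good line.

We have $dY=\mu^{-1}d(U+\mu y)+\e^{2/3}\varrho\,\Gamma\,ds$. Integrating by parts and using $\om y=0$, we obtain
\begin{equation}\label{Ys}
\frac{Y_{\varsigma_2}}\e=\e^{-1/3}\Big[-\frac m{\mu(0)}+\int_0^{\varsigma_2}\Big(\varrho\,\Gamma-\frac\om{\mu\beta}\,\chi\Big)ds\Big].
\end{equation}
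Before $\varsigma_2$, wherever $\om>0$ we have $y(s)=0$ and hence $\chi\ge0$. At these times $\varrho+\varphi''(\chi)/\varphi(\chi)\le\min(\chi,\chi_*)$. At all times the same quantity is at most $\chi_*$. Therefore, almost everywhere on $[0,\varsigma_2]$,
\begin{equation}\label{pt}
\varrho\,\Gamma-\frac\om{\mu\beta}\,\chi\le-\Gamma\,\frac{\varphi''(\chi)}{\varphi(\chi)}+\chi_*\Big(\Gamma-\frac\om{\mu\beta}\Big)_+ .
\end{equation}

By \eqref{drift}, under $\Q$ the process $U$ has drift $O(|\xi|+\e^{2/3})$ and martingale part $-\int\mu\la\cdot d\mathcal M$. The function $\chi\varphi'(\chi)$ is bounded. So It\^o's formula shows that $\varphi(\chi_s)$ has drift $\mathcal G_s\varphi(\chi_s)$, where
\[\Big|\mathcal G-\e^{-1/3}\,\Gamma\,\frac{\varphi''(\chi)}{\varphi(\chi)}\Big|\le C_\varphi\,\e^{-2/3}|\xi|+C .\]
Here $C_\varphi$ depends only on $\varphi$ and on the numbered constants. We may therefore suppose that $n$ was chosen with $C_\varphi C_5/n\le\delta$. Then \eqref{Ys}, \eqref{pt} and \eqref{beta} give, on $F$,
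\[e^{Y_{\varsigma_2}/\e}\le C\exp\big(-(J-C_7\delta-2\delta)\,\e^{-1/3}\big)\,\varphi(\chi_{\varsigma_2})\exp\Big(-\int_0^{\varsigma_2}\mathcal G\,ds\Big).\]
The product of the last two factors is a positive local martingale evaluated at $\varsigma_2$. Its integral over $F$ is at most $\sup\varphi$. By Lemma \ref{mom} and \eqref{s1},
\[\pi_\e\le Ce^{-y_0/\e}\exp\big(-(J-C_7\delta-2\delta)\,\e^{-1/3}\big).\]
Since $\delta$ is arbitrary, the second part follows from \eqref{union}.
\end{proof}

\subsection{The lower bound}

\begin{Proposition}\label{low}
Let $q\notin G_0$, $y\ge0$, $T=T(q,y)$ and $K>0$. The following bounds hold uniformly for $z\in\mathcal N_K(q)$.
\begin{enumerate}
\item There is $C$, locally uniform in $(q,y)$, such that for small $\e$
\[\e\log\Pi_\e(t,z)\ge-y-C\e^{2/3},\qquad T+C\e^{2/3}\le t\le t_1 .\]
\item For every $f\in\Opt(q,y)$ and $\tau\in\R$,
\[\e\log\Pi_\e(T+\tau\e^{2/3},z)\ge-y-\big(E_f(0)\,(\A(f)-\tau)_++o(1)\big)\,\e^{2/3}.\]
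\end{enumerate}
\end{Proposition}

\begin{proof}
We take as reference path an optimal path $f$, in the original time, so that $\theta=1$. The clock is $\vartheta(s)=s+\e^{2/3}\Delta(s)$, where $\Delta$ is a Lipschitz function with $\Delta(0)=0$, to be chosen later. Put $\Xi=\e^{-2/3}\xi$. By \eqref{taylor} and \eqref{ham}, as long as $\Xi$ stays bounded,
\begin{equation}\label{Ylow}
Y_s=y_f(s)+\e^{2/3}\int_0^sE_f\dot\Delta\,ds'-\la(s)\cdot\xi_s+\int_0^s\om\,\la\cdot\xi\,ds'+O(\e).
\end{equation}

Fix $\delta\in(0,1]$ and $h\ge1$, and put $r=\delta/(2+2\sup|\la|)$. Cut $[0,T]$ into $\lceil T/(h\e^{1/3})\rceil$ equal intervals $I_j$. Their length is $h_\e\e^{1/3}$, where $h_\e\to h$. Let $F_j$ be the event that $|\Xi|<h$ and $\la\cdot\Xi<\delta$ on $I_j$, and that $|\Xi|<r$ at the right end of $I_j$. Put
\[\Phi_j=\one_{F_j}\exp\Big(\frac1\e\int_{I_j}\om\,\la\cdot\xi\,ds\Big),\]
and let $m_j$ be the conditional $\Q$-expectation of $\Phi_j$ given the past at the left end of $I_j$. Let $\underline m_j$ be the essential infimum of $m_j$ on the event that $|\Xi|\le r$ at the left end, taken also over the initial states $z$.

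On $I_j$ we rescale time by $\e^{1/3}$. By \eqref{drift}, the process $\Xi$ then has drift $O(\e^{1/3}(1+|\Xi|))$ and diffusion matrix $\dot\vartheta\,a(\hat q)$. We apply Lemma \ref{tube} to the tube of radius $r/2$ around the segment from the initial value of $\Xi$ to $0$. This gives $\underline m_j\ge1/C$. Clearly $\Phi_j\le C$. These constants depend on $h$ and $\delta$.

Let $N$ be the $\Q$-martingale with final value $\prod_j\Phi_j/m_j$, the product being zero if some $\Phi_j$ is zero. Then $N_0=1$. If $N_s>0$, then $|\Xi|<h$ and $\la\cdot\Xi<\delta$ on $[0,s]$, and
\[\e\log N_s\le\int_0^s\om\,\la\cdot\xi\,ds'+\e^{2/3}\int_0^s\Gamma_\e\,ds'+C\e,\]
where $\Gamma_\e$ is the step function equal to $-h_\e^{-1}\log\underline m_j$ on $I_j$. As $y_f\ge0$, \eqref{Ylow} shows that $N_s\le e^{(Y_s+\kappa)/\e}$ for all $s$, with
\begin{equation}\label{kappa}
\kappa=\e^{2/3}\Big(\max_{s\le T}\int_0^s(\Gamma_\e-E_f\dot\Delta)\,ds'+2\delta\Big).
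\end{equation}
By Lemmas \ref{mom} and \ref{red}, with probability at least $C^{-1}\e\,e^{-(y+\kappa)/\e}$ there is, at time $\vartheta(T)$, a particle within $\delta\e^{2/3}$ of $G_0$ and with $|p_\e|\le K_1$. So \eqref{enter} gives
\begin{equation}\label{Pilow}
\Pi_\e(t,z)\ge\e^Ce^{-(y+\kappa)/\e}\qquad\text{if }\ T+\big(\Delta(T)+2\delta/v_0\big)\e^{2/3}\le t\le t_1 .
\end{equation}
The choice $\Delta=0$, $h=\delta=1$ proves the first part. The constants are locally uniform, by Proposition \ref{opt}.

For the second part we have to estimate $\Gamma_\e$. Let $s$ be a Lebesgue point of $\om$, and let $\mathsf W$ be a Brownian motion with covariance matrix $a(f(s))$. Define
\[\mathfrak m_h(s)=\inf_{|x|\le r}\E_x\Big[\exp\Big(\om(s)\int_0^h\la(s)\cdot\mathsf W_u\,du\Big);\ \max_{[0,h]}|\mathsf W|<h,\ \max_{[0,h]}\la(s)\cdot\mathsf W<\delta,\ |\mathsf W_h|<r\Big].\]
Consider the rescaled interval $I_j$ that contains $s$. There $\om$ tends to the constant $\om(s)$ in $L^1$, and $\la$ tends to $\la(s)$ uniformly. By Doob's inequality and Gronwall's lemma, the uniform distance between $\Xi$ and a copy of $\mathsf W$ with the same initial value tends to zero in conditional mean square, uniformly in the past. The event in the definition of $\mathfrak m_h$ is open. Hence $\liminf\underline m_j\ge\mathfrak m_h(s)$, that is,
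\begin{equation}\label{Ge}
\limsup_{\e\to0}\Gamma_\e(s)\le-h^{-1}\log\mathfrak m_h(s).
\end{equation}

Keeping $\mathsf W$ in the ball of radius $2r$, we see that $-h^{-1}\log\mathfrak m_h(s)$ is bounded above, uniformly in $h\geq1$ and $s$. Let $\rho>2r$. By the Feynman--Kac formula, its upper limit as $h\to\infty$ is at most the lowest Dirichlet eigenvalue of
\[-\tfrac12\tr\big(a(f(s))D^2\big)-\om(s)\,\la(s)\cdot x\qquad\text{in }\ \{|x|<\rho,\ \la(s)\cdot x<\delta\}.\]
As $\rho\to\infty$, this eigenvalue decreases to the bottom of the spectrum in $\{\la(s)\cdot x<\delta\}$. If $\om(s)=0$, the bottom is $0$. If $\om(s)>0$, we may assume that $a\la\cdot\la=2c$ at $s$. In the variable $\chi=\delta-\la\cdot x$, the operator then reduces to $-c\,\partial_\chi^2+\om\chi-\om\delta$ on $(0,\infty)$, with lowest eigenvalue $\varrho_*c^{1/3}\om^{2/3}-\om\delta$. In both cases the bottom is at most
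\[\Gamma_*(s):=\varrho_*\,c(f(s))^{1/3}\,\om(s)^{2/3}.\]
We use dominated convergence twice, first to choose $h$ and then in \eqref{Ge}. It gives $\int_0^T(\Gamma_\e-\Gamma_*)_+\,ds\le\delta$ for small $\e$.

Finally, for $\delta<T$ we take
\[\dot\Delta=\frac{\Gamma_*}{E_f}-\frac m\delta\,\one_{[0,\delta]},\qquad m=(\A(f)-\tau)_++\frac{2\delta}{v_0}.\]
Then $\Delta(T)+2\delta/v_0\le\tau$, and \eqref{kappa} gives $\kappa\le(mE_f(\delta)+3\delta)\,\e^{2/3}$. The second part follows from \eqref{Pilow} by letting $\delta\to0$.
\end{proof}

\subsection{End of the proofs}

It remains to show that a small value of $u_\e$ quickly grows to a value near $1$.

\begin{Lemma}\label{grow}
For every $K$ there are $K_2$ and $C$ with the following property, which holds uniformly for $|q|\le K$. Let $\e|\log\e|\le\kappa_\e\to0$, and suppose that $\Pi_\e(t_\e,\cdot)\ge e^{-\kappa_\e/\e}$ on $\mathcal N_{K_2}(q)$. Then $u_\e(t,q,p)\to1$, uniformly for $t_\e+C\kappa_\e\le t\le t_1$ and $|p|\le K$.
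\end{Lemma}

\begin{proof}
Let $K'$ be the constant that Lemma \ref{red} associates with $K$, and $K''$ the one it associates with $K'$. We apply Lemma \ref{poly} to a slow segment from $q'$ to $q$, and then Lemma \ref{comp}. For suitable $K_2$ and $C'$ this gives
\begin{equation}\label{seed}
u_\e(t,q',p')\ge e^{-C'\kappa_\e/\e}\quad\text{if }\ |p'|\le K''\ \text{ and }\ t_\e+\e+|q'-q|/v_0\le t\le t_1 .
\end{equation}

Let $s=s_\e\to0$, with $s/\e\to\infty$, and let $C_*=1+\sup|B|$. With probability tending to one, a single particle moves by at most $C_*s$ during $[0,s]$ and satisfies \eqref{reg}. Suppose that it starts from a state $z$ whose position is close to $q$, and that $u_\e(t-s,z_\e(s))\ge m$ on this event. Fix $\eta\in(0,1)$, and let $c_\eta>0$ be the minimum of $c(q',u)$ for $|q'|\le K+1$ and $u\le1-\eta$.

By the strong Markov property, \eqref{fk} remains true when the path is stopped and $g$ is replaced by the value of $u_\e$ at the stopping point. We stop at the first $r\le s$ such that $u_\e(t-r,z_\e(r))\ge1-\eta$, and at $s$ if there is none. Since $u_\e\le1$, the second alternative has probability at most $o(1)+m^{-1}e^{-c_\eta s/\e}$. As $c\ge0$, we obtain
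\begin{equation}\label{gr}
u_\e(t,z)\ge(1-\eta)\big(1-o(1)-m^{-1}e^{-c_\eta s/\e}\big).
\end{equation}
We first use \eqref{gr} and \eqref{seed} with $\eta=1/2$ and $s=2C'\kappa_\e/c_{1/2}$. This gives $u_\e(t,q',p')\ge1/4$ for $|q'-q|\le C_*\kappa_\e$, $|p'|\le K'$ and $t\ge t_\e+C\kappa_\e$. We then use \eqref{gr} again, with $m=1/4$, $s=\kappa_\e$ and $\eta$ arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $y=0$. If $\tau=\A(q)-\delta/2$, the number $J$ in Proposition \ref{up} is at least $c_0\delta/2$. Hence
\[\Pi_\e(T(q)+\tau\e^{2/3},q,p)\le\exp(-c_0\delta\e^{-1/3}/4)\]
for small $\e$. By \eqref{hit} and Lemma \ref{comp}, $u_\e\to0$ uniformly for $t\le T(q)+(\A(q)-\delta)\e^{2/3}$. In the same way, the first part of Proposition \ref{up}, with $k$ large, gives $u_\e\to0$ for $t\le T(q)-C\e|\log\e|$, locally uniformly in $q$.

The convergence to $1$ follows from Lemma \ref{grow}. For the first assertion we take $t_\e=T(q)+\A(q)\e^{2/3}$ and $\kappa_\e=\delta\e^{2/3}/C$, and we apply the second part of Proposition \ref{low} to a path with $\A(f)=\A(q)$. For the second assertion we take $t_\e=T(q)+C\e$ and $\kappa_\e=C\e|\log\e|$, and we use case (b) of Lemma \ref{poly} together with \eqref{enter}. For the third we take $t_\e=T(q)+C\e^{2/3}$ and $\kappa_\e=C\e^{2/3}$, and we use the first part of Proposition \ref{low}.

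The constants in the statement can be taken independent of $t_1$ and of the bound on $p$. Indeed, $K$ and $K_1$ enter the estimates only through terms $O(\e)$ in times and reserves, and through bounded factors. They do not affect the exponent of $\e$ in Lemma \ref{poly}. Nor does $t_1$ affect that exponent, since only boundedly many of the intervals $I$ used there have length greater than $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{comp}, we may replace $u_\e$ by $\Pi_\e$. For the lower bound in \eqref{rate}, put $y=-\tilde R(t-C\e^{2/3},q)$. Then $T(q,y)\le t-C\e^{2/3}$ by \eqref{RT}. We conclude from the first part of Proposition \ref{low} and the Lipschitz continuity of $\tilde R$ in $t$.

For the upper bound, put $t'=t+2A\e|\log\e|$ and $y=-\tilde R(t',q)$, so that $-y\le\tilde R(t,q)+C\e|\log\e|$. If $y=0$, it is enough to use $\Pi_\e\le1$. If $y>0$, then $T(q,y)=t'$. In this case \eqref{hit} and the first part of Proposition \ref{up}, with $k$ large, give $\Pi_\e(t,q,p)\le e^{-y/\e}$.

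Finally, let $0<t\le T(q)$ and $y=-\tilde R(t,q)$, so that $t=T(q,y)$. The lower bound in \eqref{ld2} is the second part of Proposition \ref{low}, with $\tau=0$. If the minimum in \eqref{ld2} is positive, the upper bound is the second part of Proposition \ref{up}. If it is zero, the upper bound follows from \eqref{rate}.
\end{proof}

\section{Some applications and remarks}\label{appl}

We begin with the branching system itself.

\begin{Theorem}
Under Hypothesis \ref{H}, for every initial state $(q,p)$ with $q\notin G_0$,
\[\lim_{\e\to0}\frac{\mathsf T_\e-T(q)}{\e^{2/3}}=\A(q)\qquad\text{in probability}.\]
\end{Theorem}

\begin{proof}
If $\tau<\A(q)$, then $\bP(\mathsf T_\e\le T(q)+\tau\e^{2/3})\to0$, by \eqref{hit} and Proposition \ref{up}. If $\tau>\A(q)$, this probability is at least $\Pi_\e(T(q)+\tau\e^{2/3},q,p)$. The latter tends to $1$, by Theorem \ref{T1} for the logistic non-linearity.
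\end{proof}

For instance, consider a branching Brownian motion in $\R^d$ with branching rate $c(x/N)$, started at $Nq$. It first reaches $NG_0$ at time $NT(q)+N^{1/3}\A(q)+o(N^{1/3})$, in probability, as $N\to\infty$.

\medskip

Next we consider Condition (N). Let $R(t,q)$ be the supremum of $\int_0^t(c-L)\,ds$ over all paths from $q$ to $G_0$, without constraint. Suppose that $R(T(q),q)=0$. This is the case under Condition (N), where $\tilde R=\min(R,0)$ (see \cite[Section 4]{cf}). Every optimal path has non-negative final reserve, so it is then a maximizer of the unconstrained problem, and its energy is constant. Thus $\A(q)=0$, and the front reaches $q$ within $O(\e|\log\e|)$ of $T(q)$.

In particular, let $b=0$ and let $c(q)=c$ be constant. Then the Huygens principle of \cite{cf}, with speed $\sqrt{2c}$ in the metric $|\si^{-1}\alpha\,dq|$, gives the arrival time with an error $O(\e|\log\e|)$. This holds at every point, including those of the cut locus. By Bramson's theorem \cite{bramson}, the order cannot be improved.

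\medskip

Now let $b=0$ and let $c(q)$ vary. On the interior zeros of the reserve we have $E_f=2c(f)$, so \eqref{A} becomes
\begin{equation}\label{Ab0}
\A(f)=\frac{\varrho_*}2\int_{\{y_f=0\}}c(f)^{-4/3}\Big(\frac d{ds}\,c(f)\Big)^{2/3}ds .
\end{equation}
The path $f$ runs against the direction of propagation. So the delay is produced where the front advances at the local KPP speed into a less favorable medium.

As an example, take $d=1$, $b=0$, $\si>0$ and $g=\one_{(-\infty,0]}$, and let $c(q)$ be non-increasing. We claim that, for $q>0$,
\begin{equation}\label{ex}
T(q)=\int_0^q\frac{\alpha}{\si\sqrt{2c}}\,dx,\qquad\A(q)=\frac{\varrho_*}{2^{7/6}}\int_0^q\Big(\frac\alpha\si\Big)^{1/3}\frac{|c'|^{2/3}}{c^{3/2}}\,dx .
\end{equation}
Indeed, let $f$ be an admissible path from $q$ to $G_0$, with duration $\theta$ and initial reserve $0$. The function $\bar c(s)=c(\min_{r\le s}f(r))$ is non-decreasing, and $\bar c\ge c(f)$. Integrating by parts and using $\bar c+L\ge2\sqrt{\bar cL}$, we get
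\[0\le\int_0^\theta\frac{dy_f}{2\bar c}\le\int_0^\theta\Big(1-\sqrt{L/\bar c}\,\Big)ds\le\theta-\int_0^q\frac{\alpha}{\si\sqrt{2c}}\,dx .\]
Equality holds throughout exactly for the decreasing path from $q$ to $0$ with $L=c$. This path is therefore the only optimal one, and \eqref{ex} follows from \eqref{Ab0}.

Here $\A(q)>0$ as soon as $c$ is not constant on $[0,q]$. So the rate $\e^{2/3}$ in Theorems \ref{T1} and \ref{T2} is optimal. The same example, with coefficients depending on the first coordinate only and with scalar $\alpha$ and $\si$, works in every dimension.

\bigskip

We close with a few remarks.

\begin{enumerate}
\item The expansions are the same for \eqref{kin} and \eqref{par}. Thus the vanishing mass approximation is correct to the order $\e^{2/3}$, also when the damping is anisotropic and state dependent.

\item The function $-\tilde R$ solves an obstacle problem for a Hamilton--Jacobi equation \cite{es}, and for \eqref{par} the function $-\e\log u_\e$ is a vanishing viscosity approximation of it. Without an obstacle, the optimal rate for uniformly convex Hamiltonians is $\e|\log\e|$ \cite{cd}. Theorem \ref{T2} shows that the obstacle changes the rate on one side only.

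\item We have not determined the coefficient of $\e|\log\e|$ when $\A(q)=0$. Nor have we treated drifts that violate \eqref{c0}. In that case the energy may vanish, and the front may also retreat.
\end{enumerate}

\end{document}
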